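\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fe}{\mathfrak e}
\newcommand{\bM}{\overline M}
\newcommand{\db}{\bar\partial}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\inte}{int}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem*{pb}{Compactification Problem}
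\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}

\begin{document}

\title[The Donaldson--Uhlenbeck compactification]{The Donaldson--Uhlenbeck compactification over a compact K\"ahler manifold is a K\"ahler space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n\ge 2$, $M$ a moduli space of stable bundles on $X$ with fixed topological type and determinant, and $\bM$ its Donaldson--Uhlenbeck compactification. On the topological space $\bM$ consider the sheaf
$$\cO_{\bM}(U):=\{f\in C(U,\C)\mid f|_{U\cap M_\reg}\hbox{ is holomorphic}\}.$$
We prove that $(\bM,\cO_{\bM})$ is a compact complex space, that $\bM\setminus M$ is an analytic subset, and that $\bM$ is K\"ahler. No algebraicity is assumed.

When $X$ is an arbitrary compact complex surface with a Gauduchon metric, we prove that $(\bM,\cO_{\bM})$ is a complex space at every point whose underlying bundle is stable.
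\end{abstract}

\subjclass[2020]{32G13, 32L05, 53C07}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and scope}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge2$, or a compact connected complex surface with a Gauduchon metric. Fix a smooth complex vector bundle $E$ of rank $r$ on $X$ and a holomorphic structure $\cD$ on $\det E$. Let $M$ be the reduced moduli space of slope stable holomorphic structures on $E$ with determinant $\cD$. The Kobayashi--Hitchin correspondence turns the points of $M$ into Hermite--Einstein connections, and gauge theory then provides a compactification $\bM$. Its points are pairs consisting of a polystable reflexive sheaf and a cycle of codimension two. The construction yields only a topological space.

\begin{pb}
Does the complex structure of $M$ extend to $\bM$?
\end{pb}

Buchdahl, Teleman and Toma \cite{BTT} ask this for Gauduchon surfaces, and answer it for $\mathrm{SU}(2)$-instantons of charge one on class VII surfaces. For K\"ahler manifolds a positive answer is a folklore conjecture, recently recorded in \cite[Conjecture 6.1]{Zh}.

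The answer is known to be positive for projective surfaces, by the work of J.~Li \cite{Li} (see also Morgan \cite{Mo}), and for projective manifolds, by the work of Greb, Sibley, Toma and Wentworth \cite{GSTW}. Their strategy is to construct a projective moduli space of sheaves from Quot schemes and from determinant line bundles attached to curves in $X$, and to compare it with $\bM$. On a general K\"ahler manifold there may be no curves, and the bundles need not be quotients of a fixed sheaf.

Our starting point is instead the theory of bundles on complex manifolds with boundary. Donaldson \cite{Do3} described Hermite--Einstein connections on a strictly pseudoconvex domain by boundary data, and asked whether bundles extend across the boundary. Teleman \cite{Te3} proves a general extension theorem of this kind, and announces a study with Toma of boundary framed torsion free sheaves. We do not use these results, but we adopt their point of view. We remove a thin neighbourhood of the bubbling set and describe nearby bundles on the remaining manifold with boundary. On each bidisc transverse to the bubbling set we extend them across the boundary, holomorphically in all parameters, to $\PP^1\times\PP^1$.

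Compared with the earlier work, this method
\begin{itemize}
\item applies to all compact K\"ahler manifolds, in every dimension and rank, with no smoothness assumption on $M$;
\item gives a local model for $\bM$ at every point, including the reducible ones;
\item shows that $\bM$ is K\"ahler;
\item applies to non-K\"ahler surfaces, for any charge.
\end{itemize}

\subsection{Main results}

Let $\cO_{\bM}$ be the sheaf of continuous functions on $\bM$ which are holomorphic on the regular locus $M_\reg$ of $M$.

\begin{thm}\label{main}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq 2$.
\begin{enumerate}
\item $(\bM,\cO_{\bM})$ is a compact weakly normal complex space, and $\bM\setminus M$ is a closed analytic subset.
\item The Petersson--Weil form of $M_\reg$ has continuous plurisubharmonic local potentials on $\bM$, and $\bM$ is a K\"ahler space.
\end{enumerate}
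\end{thm}

\begin{thm}\label{surf}
Let $X$ be a compact connected complex surface with a Gauduchon metric. The set $\bM^*$ of points of $\bM$ whose underlying bundle is stable is open. It is a weakly normal complex space for $\cO_{\bM}$, and $\bM^*\setminus M$ is a closed analytic subset of it.
\end{thm}

\begin{re}
The structure induced on $M$ is its weak normalisation, as in \cite{GSTW}. It is the usual structure wherever $M$ is normal. Any weakly normal structure on $\bM$ which extends it and has analytic boundary equals $\cO_{\bM}$.
\end{re}

\begin{re}
Reducible points must be excluded in Theorem \ref{surf}. On class VII surfaces the moduli space can contain a closed disc bounded by a circle of reducible instantons \cite{Te1}.
\end{re}

Triangulating and resolving $\bM$, we obtain:

\begin{co}
If $X$ is K\"ahler, then $M$ has the homotopy type of a finite complex, and it has a resolution which is Zariski open in a compact K\"ahler manifold.
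\end{co}

The proof goes as follows. Fix $\xi_0\in\bM$, with bubbling and singular set $S$. To a nearby bundle we attach two kinds of coordinates in a Banach space. The first is its $\db$-operator, in a fixed gauge, outside a neighbourhood of $S$. The second consists of \emph{traces}, which are integrals of holomorphic functions against the second Chern form over bidiscs transverse to $S$. Using the ADHM construction we show that the coordinates determine holomorphically the same data on larger sets. This forces them to lie in a finite dimensional analytic set $\cT$ (Proposition \ref{finite}). We then identify a neighbourhood of $\xi_0$ with the quotient of $\cT$ by a reductive group.

Several ideas are borrowed. The finiteness criterion is Douady's \cite{Dou}. The transverse bidiscs and the traces are modelled on the constructions of the cycle space by Barlet \cite{Ba} and Ang\'eniol \cite{An}. Without bubbling, the description by a reductive quotient is due to Buchdahl and Schumacher \cite{BuS}. The proof of Theorem \ref{main}(2) adapts Varouchas' proof that cycle spaces are K\"ahler \cite{Va}.

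\section{Preliminaries}

\subsection{Ideal bundles}

For a connection $\nabla$ put $c(\nabla):=\frac1{8\pi^2}\tr(F_\nabla\wedge F_\nabla)$. This form represents $-\mathrm{ch}_2$. An \emph{ideal bundle} is a pair $\xi=(\cF_\xi,C_\xi)$, where $\cF_\xi$ is a polystable reflexive sheaf of rank $r$ and determinant $\cD$, up to isomorphism, and $C_\xi$ is an effective cycle of codimension two. The sheaf carries an admissible Hermite--Einstein metric $h_\xi$, whose connection $A_\xi$ is unique. Put
$$S_\xi:=\Sing\cF_\xi\cup|C_\xi|,\qquad T_\xi:=c(A_\xi)+[C_\xi].$$
By \cite{BS}, and by \cite{LT} for Gauduchon surfaces:
\begin{enumerate}
\item[(U0)] Holomorphic homomorphisms $\Lambda^q\cF_\xi\to\Lambda^q\cF_{\xi'}$, defined outside the singular sets, are parallel.
\end{enumerate}
The space $\bM$ is a compact metrisable space of ideal bundles which contains $M$ as a dense open subset. If $\xi_i\to\xi$ in $\bM$, then:
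\begin{enumerate}
\item[(U1)] Every compact subset of $X\setminus S_\xi$ misses $S_{\xi_i}$ for large $i$, and $A_{\xi_i}\to A_\xi$ smoothly on it, after unitary identifications.
\item[(U2)] $T_{\xi_i}\to T_\xi$ as currents.
\end{enumerate}
See \cite[\S4.4]{DK} for surfaces and \cite{Ti}, \cite{TT}, \cite[\S3]{GSTW} for K\"ahler manifolds.

\subsection{Families over subsets of Banach spaces}

Let $T$ be an arbitrary subset of a complex Banach space $\BB$, with $0\in T$, and let $W$ be a complex manifold. A Banach space valued map on an open subset of $T\times W$ is \emph{holomorphic} if it is locally the restriction of a holomorphic map on an open subset of $\BB\times W$. Holomorphic families of bundles are defined by holomorphic transition matrices. We use three elementary facts.

\begin{enumerate}
\item[(B1)] Let $F(t,w)$ be holomorphic in $w$ for every $t$. If $t\mapsto F(t,\cdot)\in\ell^\infty(W)$ is holomorphic, then so is $F$. If $F$ is holomorphic near $\{0\}\times\partial\delta$, where $\delta$ is a closed affine disc in a chart, then it is holomorphic near $\{0\}\times\delta$. Both follow from Cauchy's formula, the integral being extended to bounded functions by Hahn--Banach.
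\item[(B2)] Call a holomorphic germ on $T$ at $0$ \emph{compact} if it has a holomorphic extension with compact differential at $0$. Suppose the inclusion $T\to\BB$ is compact, with extension $\Psi$. Then near $0$ the set $T$ lies in the zero set of the Fredholm map $\mathrm{id}-\Psi$, hence in a finite dimensional submanifold.
\item[(B3)] Near $\{0\}\times K$, with $K$ compact, a holomorphic family can be written as $(\cE_0,\db+\alpha_t)$, where $\alpha_0=0$ and $t\mapsto\alpha_t\in C^l$ is holomorphic for any given $l$. To see this, patch by a partition of unity the maps $\cE_0\to\cE_t$ given by local frames.
\end{enumerate}

The next lemma is a converse to (B3). We fix the Sobolev index $s=2n+5$.

\begin{lm}\label{frames}
Let $D\subset\C^d$, $d\le 2n$, be a smoothly bounded strictly pseudoconvex domain. For matrix valued $(0,1)$-forms $\alpha$ which are small in $H^s(D)$ there is an invertible matrix $g(\alpha)\in H^s(D)$, holomorphic in $\alpha$, with $g(0)=1$, such that $(\db+\alpha)g(\alpha)=0$ whenever $\db+\alpha$ is integrable.
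\end{lm}

\begin{proof}
Kohn's operators $H_q=\db^*N_q$ are bounded on $H^s$ \cite{FK}. Solve $g=1-H_1(\alpha g)$ by a Neumann series. In the integrable case $v=\db g+\alpha g$ satisfies $v=H_2\db(\alpha g)=-H_2(\alpha\wedge v)$, so $v=0$.
\end{proof}

\begin{lm}\label{hartogs}
Let $\rho$ be a smooth function on $W$. Suppose that $\{c'\le\rho\le c\}$ is compact and that the Levi form of $\rho$ has at least two positive eigenvalues there. The following objects extend uniquely from $\{\rho>c\}$ to $\{\rho>c'\}$:
\begin{enumerate}[(a)]
\item sections of a reflexive sheaf on $W$;
\item saturated coherent subsheaves of a reflexive sheaf on $W$;
\item germs along $t=0$ of sections of a holomorphic family of bundles defined near $\{0\}\times W$.
\end{enumerate}
Statement (c) also holds with continuous instead of holomorphic dependence on $t$.
\end{lm}

\begin{proof}
This is the extension theorem of Andreotti and Grauert \cite{AG} in degree zero. A point of a level $\{\rho=b\}$ has a basis of neighbourhoods which meet $\{\rho>b\}$ in connected sets containing Hartogs figures around the point. Functions therefore extend to the point by a Cauchy integral, and one lowers the level step by step. This gives (a), because a reflexive sheaf is locally the kernel of a map of free sheaves. It gives (c) by (B1). For (b), a saturated subsheaf is locally given by a meromorphic map to a Grassmannian, and one uses Levi's theorem on the Hartogs figures.
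\end{proof}

A polynomially convex compact set has a basis of neighbourhoods which are sublevel sets of strictly plurisubharmonic exhaustions. Hence:
\begin{enumerate}
\item[(H)] Let $D\subset\C^2$ be a ball or a bidisc and $K\subset D$ a polynomially convex compact set. For two holomorphic (or continuous) families defined near $\{0\}\times(\bar D\setminus K)$, an isomorphism near $\{0\}\times\partial D$ extends uniquely to one near $\{0\}\times(\bar D\setminus K)$.
\end{enumerate}

\subsection{Tubes and gauge fixing}

Let $S\subset X$ be an analytic set of codimension at least two. It has a basis of neighbourhoods which carry a smooth exhaustion $\rho$ with at least two positive Levi eigenvalues everywhere \cite{De}. A regular sublevel set $N=\{\rho<c\}\supset S$ will be called a \emph{tube}.

The Levi form of the boundary of $Y:=X\setminus N$ has a negative eigenvalue at each point. This is condition $Z(0)$ of \cite{FK}. It gives the subelliptic estimate
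$$\|u\|_{s+1/2}\le C(\|\db u\|_s+\|u\|_s)$$
for sections of any bundle which is holomorphic near $Y$. So $\db$ has closed range and finite dimensional kernel on $\cA:=\{u\in H^s(Y)\mid\db u\in H^s(Y)\}$.

Let $\cF$ be a polystable reflexive sheaf with $\Sing\cF\subset S$. We apply this to $\mathrm{End}\,\cF$, with Sobolev norms defined by a Hermite--Einstein metric and its connection. Then $\cA$ is a Banach algebra. By Lemma \ref{hartogs} the kernel of $\db$ is $\fe:=H^0(X,\mathrm{End}\,\cF)$. Let $G:=\fe^\times$, a reductive group. Let $\cH$ be the orthogonal complement of $\db\cA$ in the space of $(0,1)$-forms of class $H^s$.

\begin{lm}\label{gauge}
\begin{enumerate}
\item For small $\alpha$ there is a gauge transformation in $\cA^\times$, holomorphic in $\alpha$ and trivial for $\alpha\in\cH$, which takes $\db+\alpha$ to $\db+\kappa(\alpha)$ with $\kappa(\alpha)\in\cH$.
\item If $\alpha,\alpha'\in\cH$ are small and $h\in\cA$ satisfies $\db h=h\alpha-\alpha'h$, then $h\in\fe$.
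\end{enumerate}
\end{lm}

\begin{proof}
For (1), apply the implicit function theorem on $1+\fe^\perp$. For (2), the elements of $\fe$ are parallel and $\fe$ is closed under adjoints, so $\cH$ is an $\fe$-bimodule. Write $h=h_0+h_1\in\fe\oplus\fe^\perp$ and project the equation to $\db\cA$. This gives $\|h_1\|\le C(\|\alpha\|+\|\alpha'\|)\|h_1\|$, so $h_1=0$.
\end{proof}

Suppose $\omega$ is K\"ahler. Then $\omega^{n-1}$ is exact near $S$ for dimensional reasons. On the neighbourhoods above, Dolbeault cohomology vanishes in degrees $\ge n-1$ \cite{AG}. Removing the components of types $(n-3,n)$ and $(n,n-3)$ of a real primitive, and then solving $\db$ for its component of type $(n-2,n-1)$, we see that $\omega^{n-1}$ is $dd^c$-exact near $S$. So for every sufficiently thin tube
\begin{equation}\label{omega}
\omega^{n-1}=dd^c\eta+\omega',\qquad \supp\omega'\subset\inte Y,
\end{equation}
with $\eta$ smooth on $X$. In particular the degree of a line bundle on $X$ depends only on its topological type on $Y$.

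\subsection{Traces}

A connection on a holomorphic bundle is \emph{compatible} if its $(0,1)$-part is $\db$. Let $F^2$ denote the forms whose components contain at least two holomorphic differentials. For compatible $\nabla,\nabla'$, the form $c(\nabla)$ and the Chern--Simons form $cs(\nabla,\nabla')$ belong to $F^2$.

Let $\cE$ be a holomorphic bundle on a complex surface, $\chi$ a smooth function with compact support, and $\phi$ a holomorphic function. The \emph{trace} of $\phi$ is
$$\tau(\cE,\nabla,\chi,\phi):=\int\chi\,\phi\,c(\nabla).$$
On a surface $d\phi\wedge cs=0$, so Stokes' theorem gives
\begin{equation}\label{cs}
\tau(\cE,\nabla',\chi,\phi)-\tau(\cE,\nabla,\chi,\phi)=-\int\phi\,d\chi\wedge cs(\nabla,\nabla').
\end{equation}
Thus $\nabla$ need only be specified near $\supp d\chi$.

Locally in the parameter, a holomorphic family has fibrewise compatible connections which depend holomorphically on the parameter. For such connections its traces are holomorphic. If a family is known to be holomorphic only near $\supp d\chi$, then by \eqref{cs} the holomorphy of its traces is independent of the choice of such connections.

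Let $e:P\times D\to X$ be a holomorphic submersion, where $D\subset\C^2$, and let $\pi_*$ denote integration over $D$.

\begin{lm}\label{conv}
Suppose that $\xi_i\to\xi$ in $\bM$ and that $e(P\times\supp d\chi)$ misses $S_\xi$. On any $P'\Subset P$, the distributions $\pi_*(\chi\phi\,e^*T_{\xi_i})$ are smooth for large $i$ and converge uniformly to $\pi_*(\chi\phi\,e^*T_{\xi})$.
\end{lm}

\begin{proof}
For a closed current $T\in F^2$ of degree four, $\pi_*(\chi\,d\phi\wedge T)$ has type $(1,0)$. Hence
\begin{equation}\label{dbar}
\db\,\pi_*(\chi\phi\,T)=\pi_*(\phi\,d\chi\wedge T)^{0,1}.
\end{equation}
The right hand sides converge smoothly by (U1). Now use (U2) and elliptic regularity.
\end{proof}

\subsection{Extension from a bidisc to the quadric}

A \emph{framed bundle} is a rank $r$ holomorphic bundle on $\PP^1\times\PP^1$ trivialised along the two lines at infinity, or equivalently one on $\PP^2$ trivialised along the line at infinity. We recall their description from \cite{Do1} and \cite[Chapters 2, 3]{Na}.

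Let $\mathbb M_k$ be the variety of quadruples $(B_1,B_2,I,J)$, with $B_j\in\mathrm{End}\,\C^k$, $I:\C^r\to\C^k$ and $J:\C^k\to\C^r$, such that $[B_1,B_2]+IJ=0$. Each quadruple defines a complex of trivial bundles on $\C^2$, in degrees $-1,0,1$:
\begin{equation}\label{monad}
\C^k\xrightarrow{(B_1-z_1,\ B_2-z_2,\ J)}\C^k\oplus\C^k\oplus\C^r\xrightarrow{(z_2-B_2,\ B_1-z_1,\ I)}\C^k .
\end{equation}
The points of the reduced affine variety $\cU_k:=\mathbb M_k/\!/\mathrm{GL}_k$ are the pairs $f=(V,Z)$, where $V$ is a framed bundle, $Z$ is an effective $0$-cycle in $\C^2$, and $c_2(V)+\deg Z=k$. On the closed orbit over $f$, the complex \eqref{monad} is the direct sum of a monad with cohomology $V$ and of the Koszul complexes of the points of $Z$. The stabiliser acts only on the latter summands. By Kempf's descent lemma, the middle cohomology descends to an algebraic vector bundle $\cV$ on the open set $\{(f,z)\mid z\notin Z\}$.

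The spectrum of $B_j$ consists of the $j$-th coordinates of the points of $Z$ and of the numbers $\lambda$ such that $V$ is non-trivial on the line $z_j=\lambda$. For $z_j$ outside this spectrum, the framing extends along the lines $z_j=\mathrm{const}$ to a frame $s_j$. Explicitly,
$$s_1(v)=(0,-(B_1-z_1)^{-1}Iv,v),\qquad s_2(v)=((B_2-z_2)^{-1}Iv,0,v).$$
Hence $s_2=s_1\gamma$, where
$$\gamma=1-J(B_1-z_1)^{-1}(B_2-z_2)^{-1}I=1-\sum_{\nu\in\mathbb N^2}\gamma_\nu z_1^{-\nu_1-1}z_2^{-\nu_2-1}$$
and $\gamma_\nu=JB_1^{\nu_1}B_2^{\nu_2}I$. By Hartogs' theorem $\gamma$ determines $V$.

We define the trace of $f=(V,Z)$ to be $\tau(V,\nabla,\chi,\phi)+\sum_{x\in Z}\chi(x)\phi(x)$.

\begin{lm}\label{adhmtrace}
Suppose that $\supp d\chi$ misses the cycle of $f_0\in\cU_k$. Near $\supp d\chi$ choose compatible connections on $\cV_f$ depending holomorphically on $f$. Then the trace is holomorphic in $f$ near $f_0$.

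This remains true, jointly in $(f,p)$, after pulling back by a holomorphic family of open embeddings $j_p:B\to\C^2$, with $\chi,\phi$ defined on $B$. The traces of all $\phi$ with $\sup_B|\phi|\le1$ form a holomorphic map to $\ell^\infty$.
\end{lm}

\begin{proof}
Work locally on $\mathbb M_k$. Near $\supp d\chi$ the complex \eqref{monad} splits locally. A partition of unity therefore gives compatible connections on its terms which commute with the differentials, induce the given connection on $\cV$, and depend holomorphically on the parameters. The alternating sum of the three traces is holomorphic. Chern--Simons forms are additive for such connections, so by \eqref{cs} the sum does not depend on the choices. It is thus invariant and descends to $\cU_k$.

We evaluate it on a closed orbit. The monad contributes the trace of $V$. The Koszul complex of $x$ contributes a functional of $\phi$ which is localised in arbitrarily small balls around $x$ and is invariant under rotations about $x$. So it is a constant multiple of $\chi(x)\phi(x)$, and the constant is $\mathrm{ch}_2(\C_x)=1$.

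Finally, the traces are locally bounded uniformly in $\phi$. By Theorem B and the open mapping theorem they have uniformly bounded extensions to an ambient neighbourhood.
\end{proof}

Let $\Delta_R$ be the bidisc of radius $R$. From now on put
$$W_j:=\{z\in\Delta_3\mid|z_j|>1\},\qquad W:=W_1\cup W_2.$$
Fix $\chi_0\in C_c^\infty(\Delta_3)$ equal to $1$ near $\bar\Delta_2$. Fix a partition of unity $(\varrho_1,\varrho_2)$ on $\PP^1\times\PP^1\setminus\bar\Delta_2$ subordinate to the sets $\{|z_j|>2\}$.

Let $\cU_k'\subset\cU_k$ be the open set where both spectra lie in $\{|\lambda|<2\}$. On it we have the connection $\nabla^\gamma=\varrho_1d_1+\varrho_2d_2$, where $d_j$ makes $s_j$ parallel. Let $\hat\tau_\nu$ be the trace of $z^\nu$ for $\nabla^\gamma$ and $\chi_0$. Note that $k-\hat\tau_0=\int(1-\chi_0)c(\nabla^\gamma)$ is small when $\gamma$ is close to $1$. Consider the holomorphic map
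$$\Xi:=\big((\gamma_\nu)_{\nu_1,\nu_2<k},\ (\hat\tau_\nu)_{|\nu|\le k}\big)$$
on $\cU'_k$. Let $\cK_k\subset\cU'_k$ be the set where both spectra lie in the closed unit disc and all $|\gamma_\nu|\le1$. We regard $\cU_k$ as embedded in an affine space.

\begin{pr}\label{theta}
The set $\cK_k$ is compact. If $f_0\in\cK_k$ has $\gamma=1$, there is a holomorphic map $\Theta$ on a neighbourhood $O$ of $\Xi(f_0)$ such that $\Theta(\Xi(f))=f$ for all $f\in\cK_k\cap\Xi^{-1}(O)$.
\end{pr}

\begin{proof}
The ring of $\cU_k$ is generated by the functions $\tr w$ and the entries of the matrices $JwI$, where $w$ is a word in $B_1,B_2$. Consider the ideal generated by the entries of the $\gamma_\nu$ with $\nu_1,\nu_2<k$. By Cayley--Hamilton and the equation $[B_1,B_2]=-IJ$, it contains the entries of every $JwI$, and hence every $\tr(w[B_1,B_2])$.

The quotient ring is therefore a quotient of the ring of invariants of the commuting scheme. By \cite[Theorem 1.2.1]{GG} the latter ring is reduced, and it is the ring of $\mathrm{Sym}^k\C^2$. So our ideal defines the reduced subvariety $\mathrm{Sym}^k\C^2$ on which $V$ is trivial.

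It follows that these $\gamma_\nu$ and the coefficients of the characteristic polynomials of $B_1,B_2$ vanish simultaneously only at the vertex of the cone $\cU_k$. They are homogeneous, so they define a proper map, and $\cK_k$ is compact.

On $\mathrm{Sym}^k\C^2$ the $\hat\tau_\nu$ are the power sums, and those with $|\nu|\le k$ generate its ring. So the fibre of $\Xi$ through $f_0$ is the reduced point $f_0$. Hence $\Xi$ is an embedding near $f_0$, and the compactness of $\cK_k$ gives the claim.
\end{proof}

Let $\mathcal W$ be the Banach algebra of matrix Laurent series $\sum_{\nu\in\mathbb Z^2} g_\nu z^\nu$, with norm $\sum|g_\nu|3^{\nu_1^++\nu_2^+}$.

\begin{lm}\label{extension}
Let $\cE$ be a holomorphic bundle on $\Delta_3$, with frames on $W_1$ and $W_2$ whose transition matrix $g$ is close to $1$ in $\mathcal W$. Then $\cE$ extends to a framed bundle $V\in\cK_k$, for some $k$. The matrix $\gamma$ of $V$, and the matrices expressing $s_j$ in the given frames, are holomorphic functions of $g$ alone.
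\end{lm}

\begin{proof}
Split $\mathcal W=\mathcal W_1\oplus\mathcal W_-\oplus\mathcal W_2$ according to the conditions $\nu_2\ge0$; $\nu_1,\nu_2<0$; and $\nu_1\ge0>\nu_2$. The inverse function theorem gives a factorisation $g=g_1\gamma g_2$ with $g_j\in1+\mathcal W_j$ and $\gamma\in1+\mathcal W_-$. Absorb $g_j$ into the frame on $W_j$. The matrix $\gamma$ is holomorphic and invertible for $1<|z_1|,|z_2|\le\infty$, and equals $1$ at infinity. It defines a framed bundle outside $\bar\Delta_1$, which we glue to $\cE$. The result is trivial on the lines $z_j=\lambda$ with $|\lambda|>1$, so it belongs to $\cK_k$.
\end{proof}

\section{The proof of the main theorems}

Fix $\xi_0=(\cF,C)\in\bM$, and put $S:=S_{\xi_0}$, $A:=A_{\xi_0}$ and $m:=n-2$. In the case of Theorem \ref{surf} we assume that $\cF$ is stable.

\subsection{Coordinates near an ideal bundle}

Let $x\in S$. Choose coordinates $(u,z)\in\C^m\times\C^2$ centred at $x$ such that $S$ meets $\{0\}\times\bar\Delta_4$ only at $x$. For $p=(u,a)$ in a small polydisc $P^+\subset\C^m\times\C^m$ centred at $0$, put
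$$e(p,z):=(u+az_1,z).$$
We call $\Sigma_p:=e(p,\Delta_3)$ a \emph{slice}. We take $P^+$ so small that $e(\bar P^+\times\bar W)$ misses $S$. Then every slice meets $S$ in a finite set.

The bundle $\cF$ is trivial on $\Sigma_0\setminus\{x\}$, since the bidual of its restriction to the slice is locally free. Extend a frame to neighbourhoods of the Stein compact sets $\{0\}\times\bar W_j$. After shrinking $P^+$, the transition matrix is close to $1$ for all $p$.

Let $\cE$ be a bundle on $X$ which is identified near $e(\bar P^+\times\bar W)$ with $(\cF,\db+\alpha)$, where $\alpha$ is small. Lemmas \ref{frames} and \ref{extension} extend $\cE|_{\Sigma_p}$ to a framed bundle $V(\cE,p)$. Its matrix $\gamma(\alpha,p)$ is holomorphic in $(\alpha,p)$, and its traces $\hat\tau_\nu(\cE,p)$ are holomorphic in $p$. Let $\tau_\nu(\cE,p)$ be the trace of $z^\nu$ on $\Sigma_p$ for $A+\alpha$ and $\chi_0$. By \eqref{cs},
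\begin{equation}\label{R}
\hat\tau_\nu-\tau_\nu=R_\nu(\alpha),
\end{equation}
where $R_\nu$ is holomorphic with values in $\ell^\infty(P^+)$.

Let $\cE_i\in M$ tend to $\xi_0$, and use the identifications (U1). By Lemma \ref{conv} and \eqref{cs}, $\tau_\nu(\cE_i,\cdot)$ tends to $\tau^0_\nu:=\pi_*(\chi_0z^\nu e^*T_{\xi_0})$. So the integers $c_2(V(\cE_i,0))$ are eventually equal to some $k$. A subsequence of $V(\cE_i,0)$ converges in $\cK_k$ to a point $f_0$ with $\gamma=1$.

Apply Proposition \ref{theta} to $f_0$, and choose a small polydisc $P=U\times U^\dagger\Subset P^+$ centred at $0$. Whenever $\alpha$ is small and the $\tau_\nu$ with $|\nu|\le k$ are uniformly close to $\tau^0_\nu$ on $P$, we have $c_2(V(\cE,p))=k$ and
\begin{equation}\label{recover}
V(\cE,p)=\Theta\big(\gamma_\nu(\alpha,p),\ \tau_\nu(p)+R_\nu(\alpha)(p)\big),\qquad p\in P.
\end{equation}
We call these data a \emph{scale} $\sigma$, and put $\Omega_\sigma:=U\times\Delta_3\subset X$.

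Choose finitely many scales and open sets $\Omega'_\sigma\Subset\Omega_\sigma$ which cover $S$. Cover each set $S\cap\bar\Omega'_\sigma\cap\bar\Omega'_{\sigma'}$ by finitely many boxes $U'\times B'\Subset\Omega_\sigma\cap\Omega_{\sigma'}$, where $B'\subset\C^2$ is a ball and the side $\bar U'\times\partial B'$ misses $S$. Let $L\subset X\setminus S$ be a compact set whose interior contains
\begin{itemize}
\item the sides of the boxes, and the parts of the sets $\bar\Omega'_\sigma\cap\bar\Omega'_{\sigma'}$ outside their boxes;
\item the neighbourhoods of the sets $e_\sigma(\bar P^+_\sigma\times\bar W)$ used above;
\item the complement of $\bigcup\Omega'_\sigma$.
\end{itemize}
Finally choose a tube $N$ around $S$ with $\bar N\cap L=\emptyset$. We take it so thin that the polynomial hull of $\bar N\cap(\{u\}\times\bar\Delta_3)$ misses $L$ for every $\sigma$ and every $u\in\bar U_\sigma$. This is possible because $S$ is defined by finitely many holomorphic functions near $\bar\Omega_\sigma$. In the K\"ahler case we also require \eqref{omega}. Put $Y:=X\setminus N$ and
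$$\BB:=\cH\oplus\bigoplus_{\sigma,\ |\nu|\le k_\sigma}\ell^\infty(P_\sigma).$$

A \emph{marking} of a bundle $\cE$ on $X$ is an isomorphism $(\cF|_Y,\db+\alpha)\to\cE|_Y$ of class $\cA$, with $\alpha\in\cH$. Its \emph{coordinates} are $t:=(\alpha,\tau-\tau^0)\in\BB$.

Markings of points $\xi\in\bM$ with $S_\xi\subset N$ are defined in the same way. Their traces are the functions $\pi_*(\chi_0z^\nu e^*T_\xi)$, corrected by \eqref{cs} for the change from $A_\xi$ to $A+\alpha$. On a slice which misses $\Sing\cF_\xi$, this is the trace of $\cF_\xi$ plus the sum of $z^\nu$ over the cycle $C_\xi\cdot\Sigma_p$.

The group $G$ acts on $\BB$ by conjugation on $\cH$ and trivially on the other summands. Its elements are parallel, so this is the effect of composing a marking with an element of $G$. For small coordinates we have the following properties.
\begin{enumerate}
\item[(C1)] Two markings of the same object differ by an element of $G$. This is Lemma \ref{gauge}(2).
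\item[(C2)] The coordinates determine the object. Indeed $\alpha$ determines the sheaf by Lemma \ref{hartogs}. The traces then give the power sums of $C_\xi\cdot\Sigma_p$ for general $p$. These determine this cycle, whose degree is at most $k$ because framed bundles have $c_2\geq0$.
\item[(C3)] If $\xi_i\to\xi$ and $\xi$ is marked, then the $\xi_i$ have, for large $i$, markings whose coordinates tend to those of $\xi$. This follows from (U1) and Lemmas \ref{gauge}(1) and \ref{conv}.
\end{enumerate}

The point $\xi_0$ has coordinates $0$. Let $\cT^\circ\subset\BB$ be the set of small coordinates of marked points of $M$. Let $\cE_t$ be the bundle with coordinates $t$, and $\alpha_t$ the first component of $t$. We do not yet know that $\cE_t$ is close to $\xi_0$ in $\bM$.

\subsection{Finite dimensionality}

\begin{pr}\label{finite}
Near $0$, the set $T:=\cT^\circ\cup\{0\}$ lies in a finite dimensional complex submanifold of $\BB$.
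\end{pr}

\begin{proof}
By (B2) it suffices to prove that $t\mapsto\alpha$ and $t\mapsto\tau$ are compact germs on $T$.

\smallskip
\noindent\emph{Step 1. The maps to $\cU_k$.} By \eqref{recover} and (B1), the formula $f_\sigma(t,p):=V(\cE_t,p)$ extends to a holomorphic map $T\times P_\sigma\to\cU_{k_\sigma}$. Write $f_\sigma(0,p)=(V,Z)$. We claim that $Z$ lies in $S$.

Take $t_i\to0$ coming from a sequence in $M$ which converges to $\xi_0$. On $\Sigma_p$, the bundles $\cE_{t_i}$ converge to $\cF$ outside $S$, by (U1). As fibres of $\cV$ they converge to $V$ outside $Z$. These two continuous families agree on $W$. By (H) they agree outside the finite set $(S\cap\Sigma_p)\cup Z$.

Suppose that $x\in Z\setminus S$, and let $\chi$ be supported near $x$ and equal to $1$ near $x$. The integrals $\int\chi\,c(A_{\cE_{t_i}})$ tend to $\int\chi\,c(A)$ by (U1). By Lemma \ref{adhmtrace} they tend to $\int\chi\,c(A)+\mathrm{mult}_xZ$. This is a contradiction.

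\smallskip
\noindent\emph{Step 2. A holomorphic family outside $S$.} Lemma \ref{frames} makes $(\cE_t)$ a holomorphic family $\cE^Y$ near $\{0\}\times\inte Y$. By Step 1, the restriction of $f_\sigma^*\cV$ to $a=0$ makes it a holomorphic family $\cE^\sigma$ near $\{0\}\times(\Omega_\sigma\setminus S)$.

These families agree over $U_\sigma\times W$ by construction. By (H) and the choice of $N$, they agree over $L\cap\Omega_\sigma$. So $\cE^\sigma$ and $\cE^{\sigma'}$ agree near the sides of the boxes. By (H) they agree in the boxes outside $S$, and hence over all of $\Omega'_\sigma\cap\Omega'_{\sigma'}\setminus S$.

The restrictions of the $\cE^\sigma$ to $\Omega'_\sigma\setminus S$ and of $\cE^Y$ to $\inte L$ therefore define a holomorphic family $\cE$ near $\{0\}\times(X\setminus S)$, with $\cE_0=\cF$. By (H) again, $e_\sigma^*\cE\simeq f_\sigma^*\cV$ outside $e_\sigma^{-1}(S)$, over all of $P_\sigma$.

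\smallskip
\noindent\emph{Step 3. The germ $\alpha$ is compact.} By (B3) we can write $\cE_t=(\cF,\db+\tilde\alpha_t)$ near $Y$, where $t\mapsto\tilde\alpha_t\in C^{s+1}$ is holomorphic and $\tilde\alpha_0=0$. By Lemma \ref{gauge},
\begin{equation}\label{alpha}
\alpha_t=h_t\,\kappa(\tilde\alpha_t)\,h_t^{-1},\qquad h_t\in G .
\end{equation}
The element $h_t$ is determined by its value at a point of $\inte L$, where $\cE=\cE^Y$. So it is holomorphic in $t$. Since the inclusion $C^{s+1}\subset H^s$ is compact, so is the germ \eqref{alpha}.

\smallskip
\noindent\emph{Step 4. The germ $\tau$ is compact.} For $n=2$ it takes values in a finite dimensional space, so let $n\geq3$. We compute traces with connections $A+\tilde\alpha_t$, given by (B3) on a sufficiently large compact subset of $X\setminus S$.

Call $x\in S$ \emph{good} if, for some $\sigma'$ with $x\in\Omega'_{\sigma'}$, the set $S$ is a graph $z=b(u)$ near $x$. Use the coordinates $(u,\zeta)$, where $\zeta=z-b(u)$. After a change of parameters, the slices of $\sigma'$ near $x$ are graphs $u=u_0+a\zeta_1+O(|a|^2)$.

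Fix a cutoff $\chi(\zeta)$ with small support. By Step 2 and Lemma \ref{adhmtrace}, the traces on these graphs and their first derivatives in $a$ are holomorphic in $t$, uniformly in $u_0$ and in bounded $\phi$. The form $c(A+\tilde\alpha_t)$ near $\supp d\chi$ is also holomorphic in $t$.

For $t\in\cT^\circ$, extend $A+\tilde\alpha_t$ from there to a smooth compatible connection on $\cE_t$ near $x$, and apply Lemma \ref{slices}, proved below, to its form $c$. By that lemma and Hahn--Banach, the traces on any slice transverse to $S$ at $x$, and on all neighbouring slices, are uniformly bounded linear functionals of the data just listed. Here $\supp\chi$ is taken small in terms of the slice. So these traces are holomorphic in $t$, with values in $\ell^\infty$.

Now fix $\sigma$. Suppose that $p_1\in P^+_\sigma$ is such that $\Sigma_{p_1}$ meets $S$ transversely and only at good points. Split $\chi_0$ into cutoffs near these points and a remainder supported outside $S$. By the above, Step 2 and (B1), the functions $\hat\tau_\nu(\cE_t,p)$ are holomorphic near $(0,p_1)$.

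The projection $e^{-1}(S)\to P^+_\sigma$ is finite and $e$ is a submersion. So the excluded points $p_1$ lie locally in a proper analytic subset of $P^+_\sigma$. Every point of $P^+_\sigma$ is thus the centre of a small affine disc whose boundary contains no excluded point. By (B1), $\hat\tau_\nu$ is holomorphic near $\{0\}\times\bar P_\sigma$. By Montel's theorem, $t\mapsto\hat\tau_\nu\in\ell^\infty(P_\sigma)$ is a compact germ. By \eqref{R} and Step 3, so is $t\mapsto\tau_\nu$.
\end{proof}

Let $B\subset\C^2$ be the unit ball and $\chi\in C^\infty_c(B)$. Let $\Upsilon\in F^2$ be a smooth closed $4$-form near $\{|u_j|\le2\}\times\bar B$. For a holomorphic graph $u=\psi(\zeta)$ put
$$\tau(\psi,\phi):=\int_B\chi\,\phi\,(\psi,\mathrm{id})^*\Upsilon.$$
Define
$$\|\Upsilon\|:=\sup_{|u_j|\le 2,\ \zeta\in\supp d\chi}|\Upsilon|+\sup\Big(|\tau(u,\phi)|+\big|\partial_a\tau(u+a\zeta_1,\phi)|_{a=0}\big|\Big),$$
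where the second supremum is over $|u_j|\le1$ and holomorphic $\phi$ with $\sup_B|\phi|\le1$.

\begin{lm}\label{slices}
There is a constant $C$, depending only on $m$ and $\chi$, such that $|\tau(\psi,\phi)|\le C\|\Upsilon\|$ whenever $\psi$ and $\phi$ are holomorphic on $2B$, with $|\psi_j|\le\frac12$ and $|\phi|\le1$.
\end{lm}

\begin{proof}
Write $\equiv$ for equality up to sign and up to an error bounded by $C\|\Upsilon\|$. Put
$$\theta:=\bigwedge_{j=1}^m\frac{d(u_j-\psi_j)}{2\pi i\,(u_j-\psi_j)}.$$
Every component of $d\phi\wedge\theta\wedge\Upsilon$ contains at least $n+1$ holomorphic differentials, so this form vanishes. Hence
$$d(\chi\phi\,\theta\wedge\Upsilon)=\phi\,d\chi\wedge\theta\wedge\Upsilon.$$
Deform the cycle $\{|u_j-\lambda\psi_j|=\epsilon\hbox{ for all }j\}$ from $(\lambda,\epsilon)=(0,1)$ to $(1,1)$, and then let $\epsilon\to0$. The pull-back of $\theta\wedge\Upsilon$ to this homotopy is bounded in top degree in the radial and angular variables. Indeed, a term of $\theta$ containing $d\epsilon/\epsilon$ lacks one angular differential, which $\Upsilon$ supplies with a factor $\epsilon$. By Stokes' theorem,
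$$\tau(\psi,\phi)\equiv\int_{\Gamma\times B}\chi\phi\,\theta\wedge\Upsilon,\qquad\Gamma:=\{|u_j|=1\hbox{ for all }j\}.$$

Expand in geometric series: $\phi\theta=\sum_l\eta_l(u)\wedge\beta_l(\zeta)$, where the $\beta_l$ are holomorphic forms and $\sum\|\eta_l\|_{C^1(\Gamma)}\sup_{\frac32B}|\beta_l|\le C$. We estimate each term $\eta\wedge\beta$.

If $\beta$ has degree $0$, the term is an integral of $\tau(u,\beta)$ over $\Gamma$. If $\beta$ is exact, an integration by parts lowers its degree. This covers degree $2$. A holomorphic $1$-form can be written as $d\phi_0+\zeta_1d\phi_1$, with bounds on $B$: solve $d\zeta_1\wedge d\phi_1=d\beta$ by integrating in $\zeta_2$.

It remains to bound $\pi_*(\chi\zeta_1d\phi_1\wedge\Upsilon)$. This form has type $(1,0)$. By Cartan's formula its value on $\partial/\partial u_j$ is, up to sign,
$$\int_B\chi\,\zeta_1\,d\phi_1\wedge\iota_{\partial/\partial u_j}\Upsilon\equiv\int_B\chi\,\phi_1\,d(\zeta_1\iota_{\partial/\partial u_j}\Upsilon)=\partial_{a_j}\tau(u+a\zeta_1,\phi_1)|_{a=0}.$$
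This is controlled by $\|\Upsilon\|$.
\end{proof}

\subsection{The local model}

\begin{pr}\label{back}
If $t_i\in\cT^\circ$ tends to $0$, then $\cE_{t_i}\to\xi_0$ in $\bM$.
\end{pr}

\begin{proof}
By compactness we may assume that $\cE_{t_i}\to\xi'=(\cF',C')$. We must show that $\xi'=\xi_0$.

On each component of $S\cup S_{\xi'}$ of dimension $m$, choose a general point $x$, a small transverse surface through $x$, and a cutoff $\chi$ on it equal to $1$ near $x$. If $x\in S$, take the surface inside a slice of one of our scales. Choose a tube around $S\cup S_{\xi'}$ whose complement $Y'$ contains all the sets $\supp d\chi$ in its interior.

By Step 2 and (U1), $\cE_{t_i}|_{Y'}$ is isomorphic both to $(\cF,\db+\alpha_i)$ and to $(\cF',\db+\alpha'_i)$, where $\alpha_i,\alpha'_i\to0$. Let $h_i$ be the resulting isomorphism between these two bundles. Normalise $\Lambda^qh_i$ in $H^s(Y')$. Since $\db$ has closed range and finite dimensional kernel, a subsequence converges to a non-zero holomorphic map $\psi_q:\Lambda^q\cF\to\Lambda^q\cF'$. By Lemma \ref{hartogs} and (U0) it is parallel, so it vanishes nowhere.

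Fix a point $y\in Y'$. Passing to a subsequence, group the singular values of $h_i(y)$, in decreasing order, into clusters with bounded ratios inside each cluster and divergent ratios between clusters. In the limit we get orthogonal decompositions $\cF_y=\bigoplus V_j$ and $\cF'_y=\bigoplus V'_j$, and isomorphisms $\theta_j:V_j\to V'_j$.

Put $d_j=\dim(V_1\oplus\dots\oplus V_j)$. The map $\psi_{d_j}(y)$ has rank one and takes $\det(V_1\oplus\dots\oplus V_j)$ to $\det(V'_1\oplus\dots\oplus V'_j)$. So the holonomy preserves all the $V_j$ and $V'_j$. On $\det(V_1\oplus\dots\oplus V_j)\otimes V_{j+1}$, the map $\psi_{d_j+1}(y)$ is a non-zero multiple of $\psi_{d_j}(y)\otimes\theta_{j+1}$. So each $\theta_j$ intertwines the holonomies. Hence $\cF\simeq\cF'$ outside the singular sets, and everywhere by reflexivity.

Identify $\cF'$ with $\cF$. Apply Lemma \ref{gauge} on $Y'$. The forms $\kappa(\alpha_i)$ and $\kappa(\alpha'_i)$ are conjugate by parallel automorphisms, so they define the same connection $\nabla_i$ on $\cE_{t_i}|_{Y'}$. This connection tends to $A$ in both identifications. By Lemma \ref{conv} and \eqref{cs},
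$$\tau(\cE_{t_i},\nabla_i,\chi,1)\longrightarrow\int\chi\,c(A)+\mathrm{mult}_xC'.$$
By Step 2 and Lemma \ref{adhmtrace}, this limit is the same for all sequences in $\cT^\circ$ tending to $0$. Comparing with a sequence which converges to $\xi_0$, we get $\mathrm{mult}_xC'=\mathrm{mult}_xC$. So $C'=C$.
\end{proof}

By Proposition \ref{finite} there is a smallest finite dimensional analytic germ $\cT\subset\BB$ at $0$ which contains the germ of $\cT^\circ$. It is invariant under the unitary subgroup $K\subset G$. We use a small representative, all of whose irreducible components pass through $0$. Let $\cT^b\subset\cT$ be the set of points which are coordinates of a marked vector bundle of topological type $E$ and determinant $\cD$, not necessarily stable.

\begin{pr}\label{dense}
The set $\cT\setminus\cT^b$ is analytic, and $\cT^\circ$ is dense in $\cT$.
\end{pr}

\begin{proof}
Every holomorphic identity which holds on $\cT^\circ$ near $0$ holds on $\cT$. So the maps $f_\sigma$ extend to $\cT\times P_\sigma\to\cU_{k_\sigma}$, and $f_\sigma(t,p)$ has the matrix $\gamma$ and the traces prescribed by $t$. In the same way the family $\cE$, its isomorphisms with the $f_\sigma^*\cV$, and formula \eqref{alpha} extend to $\cT$.

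Let $\varpi:\tilde\cT\to\cT$ be a resolution. Extend $\cV$ to a coherent algebraic sheaf on $\cU_k\times\C^2$, pull it back to $\tilde\cT\times\Omega'_\sigma$, and take the bidual. These reflexive sheaves are identified with $\cE$ near $\varpi^{-1}(0)\times(\Omega'_\sigma\setminus S)$. By Hartogs' theorem the resulting transition isomorphisms extend across $\varpi^{-1}(0)\times S$. After shrinking $\cT$, we obtain a reflexive sheaf $\tilde\cE$ on $\tilde\cT\times X$.

The image $\Sigma\subset\tilde\cT$ of its singular set is analytic. If $t\in\cT^b$, then no $f_\sigma(t,p)$ has a cycle, by \eqref{recover}. So $\varpi^{-1}(\cT^b)$ misses $\Sigma$.

By the minimality of $\cT$, the set $\varpi^{-1}(\cT^\circ)$ is Zariski dense in every component of $\tilde\cT$. Hence $\Sigma$ is nowhere dense and does not disconnect any component. The bundles parametrised by $\tilde\cT\setminus\Sigma$ have topological type $E$. They have determinant $\cD$, because $\det\tilde\cE$ defines a holomorphic map $\tilde\cT\to\mathrm{Pic}(X)$.

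Such a bundle, lying over $t$, has a marking with form $\alpha_t$, by \eqref{alpha}. Its framed bundle $V'$ on $\Sigma_p$ has the same matrix $\gamma$ as $f_\sigma(t,p)=(V,Z)$, so $V'=V$. The integer $c_2(V')$ is locally constant, so it equals $k_\sigma$, and $Z=0$. Therefore the bundle has coordinates $t$. This proves that $\cT\setminus\cT^b=\varpi(\Sigma)$.

In the K\"ahler case stability is a Zariski open condition in families \cite{Te2}. So the stable bundles are dense in $\tilde\cT\setminus\Sigma$.

In the case of Theorem \ref{surf} stability is an open condition \cite{LT}. We show that it is also closed in $\cT^b$, after shrinking. Let $t_i\in\cT^\circ$ tend to $t\in\cT^b$. By Proposition \ref{back}, a subsequence of $\cE_{t_i}$ converges to a point $\xi$ near $\xi_0$, which has small coordinates. Here $G=\C^*$ acts trivially, so these coordinates are $t$, by (C1) and (C3). The bundle $\cF_\xi$ is polystable, and it is simple by Lemma \ref{gauge}(2). So it is stable, and $t\in\cT^\circ$ by (C2). Thus $\cT^\circ=\cT^b$.
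\end{proof}

The action of $G$ on $\BB$ factors through a finite dimensional algebra. So there is an equivariant linear map from $\BB$ to a finite dimensional $G$-module $\mathbb V$ which embeds the germ $\cT$. We now take for $\cT$ a closed $K$-invariant analytic subset of a small $K$-invariant Hermitian ball $\mathbf B\subset\mathbb V$.

Such a ball is orbit convex, and the following facts hold \cite{He}.
\begin{itemize}
\item The open set $G\mathbf B$ is saturated for the quotient map $\mathbb V\to\mathbb V/\!/G$.
\item For a $K$-invariant closed analytic set $\mathcal Z\subset\mathbf B$, the set $G\mathcal Z$ is closed and analytic in $G\mathbf B$, and $G\mathcal Z\cap\mathbf B=\mathcal Z$. Its image in $G\mathbf B/\!/G$ is analytic.
\item Holomorphic $K$-equivariant maps on $\mathcal Z$ extend to $G$-equivariant maps on $G\mathcal Z$.
\end{itemize}
The last fact identifies $G\cT\subset\mathbb V$ with $G\cT\subset\BB$. Let $Q$ be the image of $\cT$ in $\mathbb V/\!/G$. Its points correspond to the closed orbits in $G\cT$.

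\begin{pr}\label{closed}
The coordinates of a point $\xi\in\bM$ near $\xi_0$ have a closed $G$-orbit.
\end{pr}

\begin{proof}
They lie in $\cT$ by (C3). If $\cF$ is stable there is nothing more to prove, so assume that $X$ is K\"ahler. By the Hilbert--Mumford criterion it suffices to consider a one-parameter subgroup along which $\alpha$ has a limit. Then $\alpha$ preserves a filtration of $\cF$ by direct summands. After conjugating the subgroup we may assume that its weight spaces are orthogonal. The limit $\alpha'$ is then the block diagonal part of $\alpha$, and is small.

By Lemma \ref{hartogs}(b), each step of the filtration extends to a saturated subsheaf of $\cF_\xi$. By \eqref{omega} this subsheaf has the degree of the corresponding summand of $\cF$, and hence the slope of $\cF_\xi$. Since $\cF_\xi$ is polystable, the filtration splits. So $\db+\alpha$ and $\db+\alpha'$ are isomorphic, and $\alpha'\in G\alpha$ by Lemma \ref{gauge}(2).
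\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1) and of Theorem \ref{surf}]
By (C1) and (C3), the coordinates define a continuous map $\Phi:U\to Q$ on a compact neighbourhood $U$ of $\xi_0$. It is injective by Proposition \ref{closed} and (C2).

By Proposition \ref{back}, $\Phi(U)$ contains the image of $\cT^\circ\cap\mathbf B'$ for some smaller ball $\mathbf B'$. Since $\Phi(U)$ is compact, Proposition \ref{dense} shows that it contains the image of $\cT\cap\mathbf B'$, which is a neighbourhood of $0$ in $Q$. After shrinking, $\Phi:U\to Q$ is therefore a homeomorphism, with $U$ open.

Let $\cT_\infty\subset\cT$ be the union of $\cT\setminus\cT^b$ and of the set where $\alpha$ commutes with a non-scalar element of $\fe$. It is analytic and $K$-invariant, so its image $Q_\infty$ is analytic. A point of $Q$ belongs to $Q_\infty$ if and only if its closed orbit meets $\cT_\infty$. A polystable bundle is stable exactly when it is simple. So (C2) and Lemma \ref{gauge}(2) give $\Phi^{-1}(Q_\infty)=U\setminus M$.

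The map $\Phi$ is holomorphic on $U\cap M$, because in a Kuranishi family both $\kappa(\alpha)$ and the traces are holomorphic. Being a holomorphic homeomorphism onto $Q\setminus Q_\infty$, it is biholomorphic outside nowhere dense analytic sets. By Riemann's extension theorem, $\Phi$ identifies $\cO_{\bM}|_U$ with the sheaf of continuous functions on $Q$ which are holomorphic on $Q_\reg$. This is the structure sheaf of the weak normalisation of $Q$ \cite{AN}.

Finally, if $\cF$ is stable, then $\cF_\xi$ is simple, and hence stable, for all $\xi\in U$. So $\bM^*$ is open.
\end{proof}

\subsection{The K\"ahler structure}

Let $F^\circ$ denote the trace-free part of the curvature, and put $c^\circ:=\frac1{8\pi^2}\tr(F^\circ\wedge F^\circ)$. We use two known formulae.

For a local universal family over $M_\reg$, let $\mathbb A$ be the Chern connection of a family of Hermite--Einstein metrics. Up to a positive constant, the Petersson--Weil form is the fibre integral
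$$\Omega:=\int_Xc^\circ(\mathbb A)\wedge\omega^{n-1}.$$
It is given by the squared $L^2$ norm of the harmonic representative of a tangent vector \cite{ST}.

For two Hermitian metrics on a holomorphic bundle, the Bott--Chern form $\mathrm{BC}(h_1,h_0)$ satisfies $dd^c\mathrm{BC}(h_1,h_0)=c^\circ(h_1)-c^\circ(h_0)$. It commutes with holomorphic pull-back. Modulo the images of $\partial$ and $\db$, its variation in either metric $h$ is a constant multiple of $\tr(h^{-1}\dot h\,F_h^\circ)$ \cite{Do2}.

\begin{proof}[Proof of Theorem \ref{main}(2)]
\emph{Potentials.} We keep the chart $\Phi:U\to Q$, and let $h_0$ be the metric of $\cF$. For a holomorphic family $(\cF,\db+\alpha_b)$ on $Y$, the Chern connection of $h_0$ is $\mathbb A_0=A+\alpha_b-\alpha_b^*$. Its curvature has no component purely along the parameter space. Hence
$$\int_Yc^\circ(\mathbb A_0)\wedge\omega'=dd^cq(\alpha_b),$$
where $q(\alpha)$ is a fixed real multiple of $\int i\tr(\alpha^\circ\wedge\alpha^{\circ*})\wedge\omega'$. For $\xi\in U$, with marking $\iota$ and form $\alpha$, put
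$$\varphi(\xi):=\langle T_\xi,\eta\rangle+\int_Y\mathrm{BC}(\iota^*h_\xi,h_0)\wedge\omega'+q(\alpha).$$
By \eqref{omega}, $dd^c\varphi=\Omega$ along holomorphic families of marked stable bundles.

We check that $\varphi$ depends only on $\xi$. All summands of $\cF_\xi$ have the same slope. So \eqref{omega} gives
\begin{equation}\label{zero}
\int\tr(vF^\circ_{A_\xi})\wedge\omega'=0\quad\hbox{for every parallel endomorphism }v.
\end{equation}
Therefore the choice of $h_\xi$ does not matter. Changing $\iota$ by an element of $K$ has no effect either.

Now replace $\iota$ by $\iota e^{\lambda v}$, where $v\in\fe$ is Hermitian and $\lambda\in\C$. This is a holomorphic family of markings of a constant bundle. So $\varphi$ is harmonic in $\lambda$. It depends only on $\mathrm{Re}\,\lambda$, so it is affine.

Its derivative for real $\lambda$ is a linear combination of $\frac d{d\lambda}q(\alpha_\lambda)$ and of $\int\tr(vF^\circ_{A+\alpha_\lambda-\alpha_\lambda^*})\wedge\omega'$. The term of order zero in $\alpha$ vanishes by \eqref{zero}. The terms of order one are integrals of exact forms. The quadratic terms all contain $[v,\alpha_\lambda]$, so they are combinations of exponentials $e^{2\mu\lambda}$, where $\mu$ runs through the non-zero eigenvalues of $\mathrm{ad}\,v$. A constant of this form is zero.

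So $\varphi$ is well defined on $U$. It is continuous by (U1) and (U2).

\smallskip
\noindent\emph{A lower bound.} Shrink $U$ so that the connections $A_\xi$ are uniformly bounded in $C^{s+1}$ near $Y$. Let $\beta$ be the harmonic representative of a tangent vector to $U\cap M_\reg$. The corresponding variation of $A_\xi$ is $\beta-\beta^*$. Interior elliptic estimates give $\|\beta\|_{H^s(Y)}\le C\|\beta\|_{L^2}$. This bounds the variation of $\alpha$, of the corrections \eqref{cs}, and of the right hand side of \eqref{dbar}.

The variation of $T_\xi$ is a constant multiple of $d\tr(F_{A_\xi}\wedge(\beta-\beta^*))$. The norm $\|F_{A_\xi}\|_{L^2}$ is a topological constant. So the variation of the traces is bounded by $C\|\beta\|_{L^2}$ as a distribution on $P^+$, and then, by \eqref{dbar}, uniformly on $P$. Embedding $\mathbb V/\!/G$ in an affine space, we obtain
\begin{equation}\label{lower}
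\Omega\ge\epsilon\,dd^c|\Phi|^2\quad\hbox{on }U\cap M_\reg,\ \hbox{for some }\epsilon>0.
\end{equation}

\smallskip
\noindent\emph{Conclusion.} Cover $\bM$ by finitely many such charts $(U_j,\Phi_j,\varphi_j)$. Choose holomorphic embeddings $H_j$ of the weakly normal spaces $U_j$ in affine spaces. Choose cutoffs $\chi_j$ with compact support in $U_j$, which are smooth functions of $\Phi_j$ and have no common zero. Put $w:=\sum\chi_j^2|H_j|^2$. By Cauchy--Schwarz,
$$dd^c(\chi_j^2|H_j|^2)\ge\tfrac12\chi_j^2\,dd^c|H_j|^2-C\,dd^c|\Phi_j|^2.$$
With \eqref{lower} this gives, for small $\delta>0$,
$$\Omega+\delta\,dd^cw\ge\tfrac\delta2\sum\chi_j^2\,dd^c|H_j|^2\quad\hbox{on }M_\reg.$$
A continuous function on a reduced complex space which is plurisubharmonic outside a nowhere dense analytic set is plurisubharmonic. Indeed, its pull-back to a resolution is plurisubharmonic, so it is subharmonic on every disc, and \cite{FN} applies. Hence the $\varphi_j$ are plurisubharmonic and the $\varphi_j+\delta w$ are strictly plurisubharmonic.

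It remains to see that $\varphi_j-\varphi_l$ is, near any point $\xi$, the real part of a holomorphic function. Its pull-back to a resolution $\tilde U\to U_j\cap U_l$ is pluriharmonic, and is constant on the fibre over $\xi$. Normalise local holomorphic functions with this real part so that they are real on that fibre. They glue to a holomorphic function $F$ near the fibre.

On the fibre product of $\tilde U$ with itself, the difference of the two pull-backs of $F$ is holomorphic and purely imaginary, hence locally constant. It vanishes over $\xi$, and so over a neighbourhood of $\xi$. Thus $F$ descends to a continuous function, which is a section of $\cO_{\bM}$.

We have covered $\bM$ by open sets carrying continuous strictly plurisubharmonic functions whose differences are locally real parts of holomorphic functions. By \cite[Theorem 1]{Va}, a reduced complex space with such a cover is K\"ahler.
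\end{proof}

\end{document}
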